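\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=2cm,bottom=2.5cm,right=2cm,left=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pc}{\mathbf P^{\mathrm c}}
\newcommand{\Pf}{\mathbf P^{\mathrm f}}
\newcommand{\Zf}{Z^{\mathrm f}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{rmq}{\par\medskip\noindent\textbf{Remark: }}{\par\medskip}

\title{Condensation and path delocalisation in disordered polymer models\\ up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
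\noindent
A random copolymer at a selective interface is called delocalised if its free energy vanishes. It has long been expected that its paths then leave the interface after a bounded number of steps, but this was known only where the annealed free energy vanishes as well. We prove it in the \emph{entire} delocalised phase, \emph{including the critical curve}. The length of the polymer condenses in a single excursion, and the rest of the path converges in total variation to a grand canonical ensemble. In particular, the simple random walk copolymer scales to the Brownian meander or the Brownian excursion. The grand canonical partition function has a power tail, whose exponent takes a universal value precisely on the critical curve. For the disordered pinning model we show that the number of contacts at the critical point is tight if and only if the quenched and annealed critical points differ.
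\end{abstract}

{\small\tableofcontents}

\section{Motivation and background}

We pursue two aims. The \emph{first} is to settle the problem of path delocalisation for the random copolymer, by showing that a polymer with zero free energy touches the interface only a bounded number of times, all of them near its ends. The \emph{second} is to describe the paths at the critical point, for the copolymer and for the disordered pinning model. In the homogeneous pinning model the number of contacts at criticality grows like a power of the length. We show that it stays bounded whenever disorder shifts the critical point. Both results come from treating delocalisation as a condensation phenomenon.
\medskip

The \emph{copolymer model} goes back to Garel et al.~\cite{GHLO}, and its phase transition was established by Bolthausen and den Hollander~\cite{BdH}. A directed path of length $N$ fluctuates around the interface between two solvents, and each monomer carries a random charge that determines which solvent it prefers. In the \emph{pinning model} the charges are instead collected at the contacts with the interface. In both models the a priori probability of an excursion of length $n$ is regularly varying with index $-(1+\alpha)$. A critical curve separates the localised phase, where the free energy is positive, from the delocalised phase, where it is zero. We refer to Giacomin~\cite{Gia} for an account of the theory.
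\medskip

Vanishing of the free energy says little about the paths. For the copolymer in the interior of the delocalised phase, Biskup and den Hollander~\cite{Bis} showed that the path spends only $o(N)$ steps near the interface. Under a concentration assumption on the charges, Giacomin and Toninelli~\cite{GT05} bounded the number of monomers in the unfavourable solvent by $O(\log N)$. A logarithmic bound on the number of contacts is given by Bolthausen et al.~\cite{BdHO}. The expected behaviour, namely $O(1)$ contacts and convergence to the Brownian meander, follows from~\cite{GT05} in the \emph{annealed} delocalised phase. This region is strictly smaller than the true delocalised phase~\cite{BGLT,BdHO}. Closing the gap is an open problem discussed in~\cite{GT05}, in~\cite[Chapter~8]{Gia} and in the survey~\cite{CGT}.
\medskip

The results closest to ours concern the pinning model \emph{strictly below} its critical point. There Mourrat~\cite{Mou} proved that the partition functions are summable, and Alexander and Zygouras~\cite{AZ} proved that the contacts are tight in probability. Both arguments use the distance to the critical point as a penalty per contact. Such a penalty is not available for the copolymer, where moving into the delocalised phase penalises only excursions into one of the solvents. At criticality it is available in neither model. There the smoothing inequality of~\cite{GT06} shows that the order parameter vanishes, and the best bounds on the number of contacts that we know of are powers of~$N$, see~\cite{To07}.
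\medskip

For a polymer with zero free energy this leaves three questions.
\begin{itemize}
\item[(1)] How many contacts are there, and where are they?
\item[(2)] What does the path look like on the diffusive scale?
\item[(3)] What distinguishes the critical point from the rest of the delocalised phase?
\end{itemize}
Theorem~\ref{th:cond} answers the first question for the copolymer. One excursion takes up all but $O(1)$ of the length, and we identify the limit law of the remainder. Theorem~\ref{th:BM} deduces the Brownian scaling limits. Both theorems hold on the critical curve, so the answer to the third question has to lie in finer quantities. Theorem~\ref{th:tail} finds it in the tail of the limiting partition function, whose exponent equals $1/(1+\alpha)$ at criticality, whatever the law of the charges. Theorem~\ref{th:pin} gives a necessary and sufficient condition for tightness of the contacts in the critical pinning model.
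\medskip

Our strategy is the one that Mailler, M\"orters and Ueltschi~\cite{MMU} developed for the zero-range process with site disorder, building on Janson~\cite{Jan}. They fix the disorder and drop the constraint on the number of particles, which gives a \emph{grand canonical ensemble}. They then show that the constraint is met by a single exceptional site, while the other sites follow the grand canonical law. For us the excursion lengths play the role of the occupation numbers, and the grand canonical ensemble is a polymer of unconstrained length. Without disorder this picture is classical, see~\cite[Chapter~2]{Gia}.

Two steps need new arguments. In~\cite{MMU} the grand canonical ensemble is an explicit product measure, whereas here its existence is the main issue. We obtain it in Proposition~\ref{prop:sum} from the very fact that defeats first moment bounds, the exponential growth of the annealed partition function. Moreover our disorder is not attached to the excursions, so that paths without a condensate have to be ruled out by a decoupling argument, given in Proposition~\ref{prop:mid}. Along the way we use the rare stretch strategy of Bodineau and Giacomin~\cite{BG} and the fractional moment and coarse graining methods of~\cite{DGLT,To09}. Restarting a partition function when it first exceeds a high level, and comparing sums of partition functions with their maximum, are ideas from the work of Junk~\cite{Junk} and Junk and Lacoin~\cite{JL} on directed polymers.

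\bigskip
\noindent{\bf Notation:} We write $C$ for a finite positive constant, which may depend on the model and on exponents fixed beforehand, and may differ from line to line. For a signed measure on a countable set, $\|\cdot\|$ is its $\ell^1$-norm. We often use that $(\sum a_i)^\theta\le\sum a_i^\theta$ for $a_i\geq0$ and $0<\theta\le1$.

\section{Statement of the main results}

Let $K$ be a probability distribution on $\N=\{1,2,\dots\}$ such that, for some $\alpha>0$,
\begin{equation}\label{eq:RV}\tag{$\mathtt{RV}$}
K \text{ is strictly positive and regularly varying with index } -(1+\alpha),
\end{equation}
and let $\bar K(n)=\sum_{m>n}K(m)$. The disorder consists of two independent i.i.d.\ sequences $(\omega_i)_{i\in\Z}$ and $(\omega'_i)_{i\in\Z}$ of random variables with mean zero, variance one and all exponential moments finite. Its law is denoted by $\P$. Given $\lambda,\beta\ge0$ and $h,u\in\mathbb R$, we set
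\[
\sigma_i=-2\lambda(\omega_i+h),\qquad \xi_i=e^{\beta\omega_i'+u},\qquad S(a,b)=\sum_{a<i\le b}\sigma_i,\qquad w(a,b)=\tfrac12\big(1+e^{S(a,b)}\big).
\]
The \emph{copolymer model} is the case $\lambda>0$, $\beta=u=0$. The \emph{pinning model} is the case $\lambda=0$, $\beta>0$.
\medskip

A \emph{chain} from $a$ to $b$ consists of integers $a=t_0<\dots<t_k=b$, its \emph{contacts}, and a sign $\epsilon_i\in\{+,-\}$ for each \emph{excursion} $(t_{i-1},t_i]$. We allow $k=0$ if $a=b$. The weight of a chain $A$ is
\[
W(A)=\prod_{i=1}^k \tfrac12K(t_i-t_{i-1})\,\exp\big(\one\{\epsilon_i=-\}\,S(t_{i-1},t_i)\big)\,\xi_{t_i}.
\]
Summed over its sign, an excursion $(s,t]$ thus has weight $K(t-s)w(s,t)\xi_t$. Let $Z_{a,b}$ be the total weight of the chains from $a$ to $b$, and $Z_n=Z_{0,n}$. The \emph{constrained polymer} $\Pc_N$ is the law $W/Z_N$ on chains from $0$ to $N$. A configuration of the \emph{free polymer} $\Pf_N$ is a chain from $0$ to some $a\le N$, followed by an incomplete excursion $(a,N]$. The latter has a sign $\epsilon$ and weight $\frac12\bar K(N-a)\exp(\one\{\epsilon=-\}S(a,N))$, so that the normalising constant is
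\[
\Zf_N=\sum_{a=0}^N Z_a\,\bar K(N-a)\,w(a,N).
\]

We use the following known facts about the phase diagram.
\begin{enumerate}[(F1)]
\item The free energy $F=\lim\frac1n\log Z_n$ exists almost surely and in $L^1$, and is a nonnegative constant. There are finite critical points $h_c=h_c(\lambda)$ and $u_c=u_c(\beta)$ such that $F=0$ if and only if $h\ge h_c$ in the copolymer model, and if and only if $u\le u_c$ in the pinning model. See~\cite{Gia}.
\item In the copolymer model $h_c<h_a:=\frac1{2\lambda}\log\E e^{-2\lambda\omega_1}$ for every $\lambda>0$. See~\cite{BGLT,BdHO}.
\item In the pinning model $u_c\geq u_a:=-\log\E e^{\beta\omega_1'}$. Let $r(n)$ be the probability that a renewal process started at zero with increment law $K$ visits $n$. Then $u_c>u_a$ for all $\beta>0$ if and only if $\sum_n r(n)^2=\infty$. This includes all $\alpha>\frac12$, and the return times of simple random walk. See Berger and Lacoin~\cite{BL}.
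\end{enumerate}
Here $h_a$ and $u_a$ are the annealed critical points: $\E Z_n$ grows exponentially if $h<h_a$, respectively if $u>u_a$.
\medskip

We now drop the constraint on the length. For a chain $B$ from $b$ to $N$ let $W'(B)=\xi_bW(B)/\xi_N$, which is its weight when read from right to left. Define
\[
G=\sum_{n\ge0}Z_n\qquad\text{and}\qquad G_N'=\sum_{b\le N}\frac{\xi_bZ_{b,N}}{\xi_N}.
\]
By reflection, $G_N'$ has the same law as $G$. If these sums are finite, the \emph{grand canonical ensembles} are the probability measures $\Q=W/G$ on all chains starting at $0$, and $\Q'_N=W'/G'_N$ on all chains ending at $N$.

The \emph{long excursion} is the incomplete excursion in the free case, and the first excursion of maximal length in the constrained case. We denote by $A_N$ the chain to its left and, in the constrained case, by $B_N$ the chain to its right. Finally, let $w_\infty=\frac12$ if $\lambda>0$ and $w_\infty=1$ if $\lambda=0$.

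\begin{thm}[Condensation]\label{th:cond}
Consider the copolymer model with any $\lambda>0$ and $h\ge h_c(\lambda)$. Then $G<\infty$ almost surely, and the following limits hold in $\P$-probability as $N\uparrow\infty$.
\begin{enumerate}[(i)]
\item For the constrained polymer,
\[
\big\|\Pc_N\big((A_N,B_N)\in\cdot\,\big)-\Q\otimes\Q_N'\big\|\to0\qquad\text{and}\qquad \frac{Z_N}{K(N)\,\xi_N\,G\,G_N'}\to w_\infty .
\]
\item For the free polymer,
\[
\big\|\Pf_N(A_N\in\cdot\,)-\Q\big\|\to0\qquad\text{and}\qquad \frac{\Zf_N}{\bar K(N)\,G}\to w_\infty.
\]
\item In both cases the probability that the long excursion has sign $+$ tends to one.
\end{enumerate}
\end{thm}

As $\Q$ is a law on finite chains, the theorem implies
\begin{equation}\label{eq:tight}
\lim_{L\uparrow\infty}\limsup_{N\uparrow\infty}\E\,\Pc_N\big(\text{a contact in }(L,N-L)\big)=0,\qquad
\lim_{L\uparrow\infty}\limsup_{N\uparrow\infty}\E\,\Pf_N\big(\text{a contact in }(L,N]\big)=0.
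\end{equation}
In particular, the number of contacts and the number of monomers in the unfavourable solvent are tight.
\medskip

The next result concerns the original model of~\cite{BdH}. Let $(Y_n)_{0\le n\le 2N}$ be a simple random walk started at zero, conditioned on $Y_{2N}=0$ in the constrained case, and reweight its law by
\[
\exp\Big(-2\lambda\sum_{n=1}^{2N}(\omega_n+h)\one\{Y_{n-1}+Y_n<0\}\Big).
\]
We interpolate the path linearly and write $\mathbf E_N$ for expectation under the normalised law.

\begin{thm}[Scaling limit]\label{th:BM}
Suppose that $\lambda>0$ and that the free energy of the simple random walk copolymer is zero. Then, for every bounded continuous $f\colon C[0,1]\to\mathbb R$, in $\P$-probability,
\[
\mathbf E_N\, f\Big(\big(\tfrac1{\sqrt{2N}}Y_{2Nt}\big)_{0\le t\le1}\Big)\to E f(\mathcal B),
\]
where $\mathcal B$ is the Brownian meander in the free case and the positive normalised Brownian excursion in the constrained case.
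\end{thm}

Criticality becomes visible in the law of the grand canonical partition function.

\begin{thm}[Universal tail at criticality]\label{th:tail}
Consider the copolymer model with $h_c\le h<h_a$, or the pinning model with $u_a<u\le u_c$. There exists $\kappa\in[\frac1{1+\alpha},1)$ such that, as $x\uparrow\infty$,
\[
x^{-\kappa-o(1)}\le\P(G>x)\le Cx^{-\kappa}.
\]
We have $\kappa=\frac1{1+\alpha}$ if and only if $h=h_c$, respectively $u=u_c$.
\end{thm}

Our last theorem shows that a shift of the critical point can be read off the critical paths.

\begin{thm}[The critical pinning model]\label{th:pin}
Consider the pinning model with $\beta>0$ and $u=u_c(\beta)$.
\begin{enumerate}[(i)]
\item If $u_c>u_a$, then $G<\infty$ almost surely, and Theorem~\ref{th:cond}(i),(ii) and~\eqref{eq:tight} hold.
\item If $u_c=u_a$, then $G=\infty$ almost surely and, for every $L$, we have $\Pf_N(\text{at most $L$ contacts})\to0$ in $\P$-probability.
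\end{enumerate}
\end{thm}

\begin{rmq}
By (F3), case (i) applies at every $\beta>0$ if $\alpha>\frac12$, and for simple random walk. Our proof of Theorem~\ref{th:cond}(i),(ii) also covers the pinning model with $u<u_c$, where tightness is due to~\cite{AZ}. It covers the model with both kinds of disorder whenever $F=0$ and $\E Z_n>1$ for some~$n$. Almost sure tightness cannot be expected in general: it is shown in~\cite{AZ} that, at low temperature, the delocalised pinning model can have of order $\log N$ contacts along a random subsequence.
\end{rmq}

In Section~\ref{sec:gc} we show that the grand canonical ensemble exists. In Section~\ref{sec:cond} we compare it with the polymer of fixed length and prove Theorems~\ref{th:cond}, \ref{th:BM} and~\ref{th:pin}(i). Theorem~\ref{th:tail} is proved in Section~\ref{sec:tail} and Theorem~\ref{th:pin}(ii) in Section~\ref{sec:pin}. Section~\ref{sec:open} discusses some remaining problems, and Appendix~\ref{app} contains the facts on regular variation that we need.

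\section{The grand canonical ensemble}\label{sec:gc}

In this section the parameters are arbitrary unless stated otherwise. The variable $Z_{a,b}$ is a function of $(\sigma_i,\xi_i)_{a<i\le b}$, has the law of $Z_{b-a}$, and has all moments. Concatenation of chains gives
\begin{equation}\label{eq:super}
Z_{a,c}\ge Z_{a,b}\,Z_{b,c}\qquad\text{for }a\le b\le c.
\end{equation}
Let $\mathcal F_n$ be the $\sigma$-field generated by $(\sigma_i,\xi_i)_{i\le n}$. With the convention $\sup\emptyset=0$, define
\begin{equation}\label{eq:kappa}
\kappa=\sup\big\{\theta>0\colon \E Z_n^\theta\le1\text{ for all }n\big\}\in[0,\infty].
\end{equation}

\begin{lem}[Fractional moments]\label{lem:mom}
Let $0<\theta<\infty$.
\begin{enumerate}[(i)]
\item If $\theta\le\kappa$, then $\E Z_n^\theta\le1$ for all $n$. If $\theta>\kappa$, then $\sup_n\E Z_n^\theta=\infty$.
\item If $\theta<\kappa$ and $\lambda>0$, then $\E e^{\theta\sigma_1}<1$.
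\item If $\theta>\kappa$, then there are $m\in\N$ and $y>1$ such that
\begin{equation}\label{eq:seed}
\P(Z_{jm}\ge y^j)\ge y^{-j\theta}\qquad\text{for all }j\in\N.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ The first claim follows from Jensen's inequality and the continuity of $\theta\mapsto\E Z_n^\theta$. If $\theta>\kappa$, then $\E Z_n^\theta>1$ for some $n$, and $\E Z_{jn}^\theta\ge(\E Z_n^\theta)^j\to\infty$ by~\eqref{eq:super}.

$(ii)$ Take $\theta<\theta'<\kappa$. The chain made of one negative excursion gives $1\ge (K(n)/2)^{\theta'}\,\E\xi_1^{\theta'}\,(\E e^{\theta'\sigma_1})^n$ for all $n$. Hence $\E e^{\theta'\sigma_1}\le1$, and the claim follows from the strict convexity of $t\mapsto\E e^{t\sigma_1}$.

$(iii)$ Suppose that $\P(Z_m\ge y)\le y^{-\theta}$ for all $m\in\N$ and $y>1$. Then $\sup_m\E Z_m^{\theta'}<\infty$ for $\theta'\in(\kappa,\theta)$, contradicting~$(i)$. This gives~\eqref{eq:seed} for $j=1$. The general case follows from~\eqref{eq:super} and independence.
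\end{proof}

The next lemma is the rare stretch argument of~\cite{BG}, applied to the stretches in~\eqref{eq:seed}.

\begin{lem}[Rare stretches]\label{lem:rare}
If $F=0$, then $\kappa\ge\frac1{1+\alpha}$.
\end{lem}

\begin{proof}
Suppose not, and choose $\theta>\kappa$ and $\gamma'>1+\alpha$ with $\gamma'\theta<1$. Take $m,y$ from~\eqref{eq:seed}, and $c_0>0$ with $\P(\xi_1\ge c_0)\ge\frac12$. Fix $j\in\N$ and cut $\N$ into blocks of length $\ell=jm+1$. Call a block $(s,s+\ell]$ \emph{good} if $\xi_{s+1}\ge c_0$ and $Z_{s+1,s+\ell}\ge y^j$. Blocks are good independently, with probability at least $\frac12y^{-j\theta}$. Write the indices of the good blocks as $T_1,T_1+T_2,\dots$. The $T_i$ are i.i.d.\ with $\E T_1\le2y^{j\theta}$.

Consider the chains that reach the first site of each good block by one positive excursion, starting from the last site of the previous good block or from the origin. Since $K(n)\ge C^{-1}n^{-\gamma'}$ by~\eqref{eq:potter}, they give
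\[
\log Z_{(T_1+\dots+T_k)\ell}\ge\sum_{i=1}^k\big(j\log y-\gamma'\log(T_i\ell)-C\big),
\]
with $C$ independent of $j$. By Jensen's inequality each summand has mean at least $(1-\gamma'\theta)j\log y-\gamma'\log(2\ell)-C$, which is positive for large $j$. The law of large numbers then gives $F>0$.
\end{proof}

For $x>1$ let $\tau_x=\inf\{n\ge0\colon Z_n\ge x\}$.

\begin{lem}[Maximal inequality]\label{lem:max}
If $0<\kappa<\infty$, then $\P(\tau_x<\infty)\le x^{-\kappa}$ for all $x>1$.
\end{lem}

\begin{proof}
On $\{\tau_x<\infty\}$ the disorder after the stopping time $\tau_x$ is an independent copy of the original one. Restarting $j$ times and using~\eqref{eq:super}, Markov's inequality and Lemma~\ref{lem:mom}$(i)$, we get, for every $L\in\N$,
\[
\P(\tau_x\le L)^j\le\P\Big(\max_{1\le n\le jL}Z_n\ge x^j\Big)\le jL\,x^{-j\kappa}.
\]
Take $j$th roots, and let first $j$ and then $L$ tend to infinity.
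\end{proof}

So far we know that $F=0$ forces the sequence $(Z_n)$ to be bounded. The key step is to pass from boundedness to summability. At any time $n$, a favourable stretch may begin and lift the partition function from $Z_n$ to the level~$x$. If $\kappa<1$, the probability of this is much larger than $Z_n/x$ when the latter is small. Hence the sum of the $Z_n$ is unlikely to grow far beyond $x$ before a single term reaches~$x$.

\begin{prop}[Existence of the grand canonical ensemble]\label{prop:sum}
If $0<\kappa<1$, then $\P(G>x)\le Cx^{-\kappa}$ for all $x>1$.
\end{prop}

\begin{proof}
Fix $\theta\in(\kappa,1)$ and take $m,y$ from~\eqref{eq:seed}. Let $x>1$ and $\tau=\tau_x$. On $\{n<\tau\}$ let $j_n\ge1$ be the $\mathcal F_n$-measurable integer with
\[
y^{j_n-1}Z_n<x\le y^{j_n}Z_n,
\]
and define the event
\[
\mathcal E_n=\big\{n<\tau\text{ and }Z_{n,n+j_nm}\ge y^{j_n}\big\}.
\]
By~\eqref{eq:seed} we have $\P(\mathcal E_n\,|\,\mathcal F_n)\ge y^{-\theta j_n}$ on $\{n<\tau\}$. Therefore, on this event,
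\[
Z_n\le xy\cdot y^{-j_n}\le xy\cdot y^{-(1-\theta)j_n}\,\P(\mathcal E_n\,|\,\mathcal F_n).
\]
Summing over $n$ and taking expectations gives
\begin{equation}\label{eq:count}
\E\sum_{n<\tau}Z_n\le xy\;\E\sum_{n<\tau}y^{-(1-\theta)j_n}\one_{\mathcal E_n}.
\end{equation}
On $\mathcal E_n$ we have $Z_{n+j_nm}\ge x$ by~\eqref{eq:super}. Hence $\tau$ is finite and $j_n\ge(\tau-n)/m$. The sum on the right of~\eqref{eq:count} is thus at most $\one\{\tau<\infty\}\sum_{k\ge1}y^{-(1-\theta)k/m}$. We obtain
\[
\E\sum_{n<\tau}Z_n\le Cx\,\P(\tau<\infty),
\]
with $C$ independent of $x$. As $G=\sum_{n<\tau}Z_n$ on $\{\tau=\infty\}$, Markov's inequality yields $\P(G>x)\le(1+C)\,\P(\tau<\infty)$. Now apply Lemma~\ref{lem:max}.
\end{proof}

All that the next section requires is an exponent $\theta$ with
\begin{equation}\label{eq:H}\tag{$\mathtt{GC}$}
0<\theta<\min\{\kappa,1\}\qquad\text{and}\qquad\E G^\theta<\infty.
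\end{equation}

\begin{cor}\label{cor:H}
Condition~\eqref{eq:H} holds for every $0<\theta<\frac1{1+\alpha}$ in each of the following cases:
\begin{enumerate}[(a)]
\item $F=0$ and $\E Z_n>1$ for some $n$;
\item the copolymer model with $h\ge h_c$;
\item the pinning model with $u<u_c$, or with $u=u_c>u_a$.
\end{enumerate}
\end{cor}

\begin{proof}
In all cases $F=0$, so that $\kappa\ge\frac1{1+\alpha}$ by Lemma~\ref{lem:rare}. In case (a) we have $\kappa<1$ by Lemma~\ref{lem:mom}$(i)$, and Proposition~\ref{prop:sum} applies. By (F2) the copolymer at $h=h_c$ falls under (a). Since $G$ is nonincreasing in $h$, this proves~(b). If $u_c>u_a$, the pinning model at $u=u_c$ falls under (a), and $G$ is nondecreasing in $u$. Finally, if $u<u_c=u_a$, then $\E\xi_1<1$ and $\E G=\sum_{k\geq0}(\E\xi_1)^k<\infty$.
\end{proof}

\section{Condensation in a single excursion}\label{sec:cond}

Throughout this section we fix $\theta$ satisfying~\eqref{eq:H}. Let $G_{>L}=\sum_{n>L}Z_n$, so that $\E G_{>L}^\theta\to0$ as $L\uparrow\infty$ by dominated convergence. If $\lambda>0$ we write $\rho=\E e^{\theta\sigma_1}$, which is less than one by Lemma~\ref{lem:mom}$(ii)$.

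Our main task is to show that the chains with a contact far from both ends have total weight $o(K(N))$. To do so we cut them into pieces that depend on disjoint parts of the disorder. Let $\bar w(a,b)=\max\{1,e^{S(a,b)}\}$. Then
\begin{equation}\label{eq:w}
w\le\bar w\le2w\qquad\text{and}\qquad\bar w(a,c)\le\bar w(a,b)\,\bar w(b,c)\quad\text{for }a\le b\le c.
\end{equation}
To a block $(s,t]$ of integers we attach the variable
\begin{equation}\label{eq:Xi}
\Xi(s,t)=\sum_{s<a\le b\le t}\sqrt{K(a-s)}\;\bar w(s,a)\;\xi_aZ_{a,b}\;\bar w(b,t)\,\sqrt{K(t+1-b)} .
\end{equation}
Here $a$ and $b$ stand for the first and last contact in the block. The square roots are the shares of the block in the cost of the incoming and outgoing excursions. The variable $\Xi(s,t)$ depends only on $(\sigma_i,\xi_i)_{s<i\le t}$. We set
\[
x_\ell(\theta)=\E\,\Xi(0,\ell)^\theta<\infty.
\]

\begin{lem}\label{lem:block}
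Under~\eqref{eq:H} we have $x_\ell(\theta)\to0$ as $\ell\uparrow\infty$.
\end{lem}

\begin{proof}
For $1\le a\le b\le\ell$ let $v(a,b)=\bar w(0,a)\,\xi_aZ_{a,b}\,\bar w(b,\ell+1)$, and put
\[
\tilde\Xi=\sum_{a\le b}\sqrt{K(a)K(\ell+1-b)}\;v(a,b).
\]
We have $\tilde\Xi\ge\min\{1,e^{\sigma_{\ell+1}}\}\,\Xi(0,\ell)$, where the two factors are independent. Hence $x_\ell(\theta)\le C\,\E\tilde\Xi^\theta$.

Decomposing $Z_b$ according to its first excursion gives $\sum_{a=1}^bK(a)w(0,a)\xi_aZ_{a,b}=Z_b$. By~\eqref{eq:w}, for $L\geq0$,
\[
U(L):=\sum_{a\le b,\ b>L}K(a)\,v(a,b)\le2\sum_{L<b\le\ell}Z_b\,\bar w(b,\ell+1).
\]
If $\lambda=0$, this is at most $2G_{>L}$. If $\lambda>0$, we use $\bar w\le1+e^S$ and the independence of $Z_b$ and $S(b,\ell+1)$ to get
\[
\E U(L)^\theta\le2\,\E G_{>L}^\theta+2\sum_{L<b\le\ell}\rho^{\ell+1-b}\,\E Z_b^\theta .
\]
In both cases $\E U(L)^\theta\le C\,\E G_{>L}^\theta$, uniformly in $\ell$ and $L$.

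The law of the array $v$ is invariant under the reflection $(a,b)\mapsto(\ell+1-b,\ell+1-a)$. In particular, $U'=\sum_{a\le b}K(\ell+1-b)v(a,b)$ has the law of $U(0)$. Let $\tilde\Xi_+$ be the part of $\tilde\Xi$ with $b>\ell/2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\tilde\Xi_+\le\sqrt{U(\ell/2)\,U'}.
\end{equation}
The reflection maps every pair with $b\le\ell/2$ to a pair whose second entry exceeds $\ell/2$. Thus $\tilde\Xi-\tilde\Xi_+$ is bounded by a variable with the law of $\tilde\Xi_+$. A second application of Cauchy--Schwarz yields
\[
\E\tilde\Xi^\theta\le2\,\E\tilde\Xi_+^\theta\le C\big(\E G_{>\ell/2}^\theta\;\E G^\theta\big)^{1/2}\to0. \qedhere
\]
\end{proof}

For $N\ge8$ let $k$ be the integer with $2^{k+2}\le N<2^{k+3}$. We partition $\{1,\dots,N-1\}$ into consecutive blocks $I_{-k},\dots,I_k$, given by
\[
I_0=\{2^k,\dots,N-2^k\},\qquad I_{-j}=\{2^{k-j},\dots,2^{k-j+1}-1\},\qquad I_j=N-I_{-j}\qquad(1\le j\le k).
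\]
Write $I_q=(s_q,t_q]$, and note that $|I_0|\ge N/2$ and $|I_q|\le2^{k-|q|+3}$ for all $q$. Let $Z_N^{\rm mid}$ be the total weight of the chains from $0$ to $N$ with a contact in $I_0$.

\begin{prop}[No contact in the bulk]\label{prop:mid}
Under~\eqref{eq:H} we have $Z_N^{\rm mid}/K(N)\to0$ in $\P$-probability.
\end{prop}

\begin{proof}
Define $\Lambda^-(s)=\sup_{n\le s}\bar w(n,s)$ and $\Lambda^+(t)=\sup_{n\ge t}\bar w(t,n)$. These variables equal one if $\lambda=0$. If $\lambda>0$, their $\theta$th moments are at most $\sum_{n\ge0}\rho^n<\infty$.

Given a chain with a contact in $I_0$, let $I_{-i},\dots,I_j$ be the maximal run of consecutive blocks that includes $I_0$ and in which every block contains a contact. Here $0\le i,j\le k$. We bound the weights of three kinds of excursions.
\smallskip

\emph{Excursions between blocks of the run.} Let $(b,a]$ be an excursion with $b\in I_q$ and $a\in I_{q+1}$, and recall that $t_q=s_{q+1}$. Its length is at least $\max\{t_q+1-b,\,a-s_{q+1}\}$. By~\eqref{eq:potter} and~\eqref{eq:w},
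\[
K(a-b)\,w(b,a)\le C\,\bar w(b,t_q)\sqrt{K(t_q+1-b)}\cdot\sqrt{K(a-s_{q+1})}\;\bar w(s_{q+1},a).
\]

\emph{The excursion entering the run.} Call it $(a^-,a]$, so that $a^-\le s_{-i}<a$. If $i<k$ it jumps over $I_{-i-1}$, and if $i=k$ it has length one. In both cases its length is at least $2^{k-i-1}$, which is at least $(a-s_{-i})/16$ and at least $2^{-i-4}N$. By~\eqref{eq:potter} we therefore have both $K(a-a^-)\le CK(a-s_{-i})$ and $K(a-a^-)\le C^{i+1}K(N)$. Taking the geometric mean,
\[
K(a-a^-)\,w(a^-,a)\le C^{i+1}\sqrt{K(N)}\;\Lambda^-(s_{-i})\cdot\sqrt{K(a-s_{-i})}\;\bar w(s_{-i},a).
\]

\emph{The excursion leaving the run.} Call it $(b,b^+]$, so that $b\le t_j<b^+$. In the same way,
\[
K(b^+-b)\,w(b,b^+)\le\bar w(b,t_j)\sqrt{K(t_j+1-b)}\cdot C^{j+1}\sqrt{K(N)}\;\Lambda^+(t_j).
\]

We now sum over all chains with given $i$ and $j$. The part before $a^-$ contributes at most $G$. The part after $b^+$, together with the factor $\xi_{b^+}$, contributes at most $\xi_NG_N'$. Each block of the run contributes at most its variable~\eqref{eq:Xi}. Hence there is a constant $C_1$, independent of $N$, such that
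\begin{equation}\label{eq:mid}
\frac{Z_N^{\rm mid}}{K(N)}\le G\,\xi_NG_N'\,\Sigma_N,\qquad\text{where}\quad
\Sigma_N=\sum_{i,j=0}^k\Lambda^-(s_{-i})\,\Lambda^+(t_j)\prod_{q=-i}^j\big(C_1\,\Xi(s_q,t_q)\big).
\end{equation}
The factors in each summand of $\Sigma_N$ depend on disjoint parts of the disorder, so that
\[
\E\Sigma_N^\theta\le C\sum_{i,j=0}^k\ \prod_{q=-i}^j\big(C_1^\theta\,x_{|I_q|}(\theta)\big).
\]
By Lemma~\ref{lem:block} there is $\ell_0$ with $C_1^\theta x_\ell(\theta)\le\frac12$ for all $\ell\ge\ell_0$. At most $2(1+\log_2\ell_0)$ blocks are shorter than $\ell_0$, and their factors are bounded. Each product is thus at most $C2^{-i-j}x_{|I_0|}(\theta)$, and $\E\Sigma_N^\theta\le Cx_{|I_0|}(\theta)\to0$. As the sequence $G\xi_NG_N'$ is tight, the claim follows from~\eqref{eq:mid}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:cond} and~\ref{th:pin}(i)]
By Corollary~\ref{cor:H} we may assume~\eqref{eq:H}, and in particular $G<\infty$ almost surely. All limits below are in $\P$-probability. If $\lambda>0$, the maximum of $e^{\theta S(a,b)}$ over $0\le a\le b\le N$ with $b-a\ge N/2$ has expectation at most $(N+1)^2\rho^{N/2}$. If $\lambda=0$, then $w=1$. In both cases
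\begin{equation}\label{eq:winf}
\max\big\{|w(a,b)-w_\infty|\colon 0\le a\le b\le N,\ b-a\ge N/2\big\}\to0 .
\end{equation}
We shall also use that, for nonzero finite measures $\nu,\nu'$ with $\|\nu'\|\ge1$,
\begin{equation}\label{eq:norm}
\Big\|\frac{\nu}{\|\nu\|}-\frac{\nu'}{\|\nu'\|}\Big\|\le2\|\nu-\nu'\|\qquad\text{and}\qquad\Big|\frac{\|\nu\|}{\|\nu'\|}-1\Big|\le\|\nu-\nu'\|.
\end{equation}

\noindent{\bf (i) The constrained polymer.} Consider the measure $W/(w_\infty K(N)\xi_N)$ on chains from $0$ to $N$, and let $\nu_N$ be its image under $(A_N,B_N)$. If a chain has no contact in $I_0$, the excursion $(a,b]$ that jumps over $I_0$ is longer than $N/2$ and is therefore the long excursion. Consider a pair $(A,B)$, where $A$ ends at $a<2^k$ and $B$ starts at $b>N-2^k$. The chains without a contact in $I_0$ give it the mass
\[
W(A)\,W'(B)\,\chi_N(a,b),\qquad\text{where}\quad\chi_N(a,b)=\frac{K(b-a)}{K(N)}\,\frac{w(a,b)}{w_\infty}.
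\]
By~\eqref{eq:potter} and~\eqref{eq:winf}, with probability tending to one, $\chi_N(a,b)\le C$ for all these $a,b$. For fixed $L$, \eqref{eq:RV} and~\eqref{eq:winf} show that $\delta_{N,L}:=\max_{a\le L,\,b\ge N-L}|\chi_N(a,b)-1|\to0$. Let $G'_{N,>L}$ be the part of $G_N'$ with $b<N-L$, which has the law of $G_{>L}$. With probability tending to one,
\[
\|\nu_N-W\otimes W'\|\le\frac{Z_N^{\rm mid}}{w_\infty K(N)\xi_N}+\delta_{N,L}\,GG_N'+C\big(G_{>L}\,G_N'+G\,G'_{N,>L}\big).
\]
The first term tends to zero by Proposition~\ref{prop:mid}, and so does the second. The third tends to zero as $L\uparrow\infty$, uniformly in $N$. Hence the left hand side tends to zero. The measure $W\otimes W'$ has mass $GG_N'\ge1$, so~\eqref{eq:norm} gives both claims of~(i), and with them the first half of~\eqref{eq:tight}.
\medskip

\noindent{\bf (ii) The free polymer.} We first show that
\[
R_N:=\sum_{N/2<a\le N}Z_a\,\frac{\bar K(N-a)}{\bar K(N)}\,w(a,N)\to0,
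\]
by comparison with the constrained polymer of length $N+1$. By~\eqref{eq:kara} and the definition of $w$,
\[
\frac{\bar K(N-a)}{\bar K(N)}\le C\,\frac{N+1-a}{N}\,\frac{K(N+1-a)}{K(N+1)}\qquad\text{and}\qquad w(a,N)\le e^{|\sigma_{N+1}|}\,w(a,N+1).
\]
Under $\Pc_{N+1}$ the last excursion starts at $a$ with probability $Z_aK(N+1-a)w(a,N+1)\xi_{N+1}/Z_{N+1}$. We separate the terms with $N+1-a\le L$ from the others and get, for $N\ge2L$,
\[
R_N\le C\,\frac{e^{|\sigma_{N+1}|}\,Z_{N+1}}{K(N+1)\,\xi_{N+1}}\,\Big(\frac LN+\Pc_{N+1}\big(\text{a contact in }(L,N+1-L)\big)\Big).
\]
By (i) the prefactor is tight, and the bracket vanishes as first $N$ and then $L$ tend to infinity. Thus $R_N\to0$.

Now divide the weights of the free polymer by $w_\infty\bar K(N)$. The event $\{A_N=A\}$, for a chain $A$ ending at $a\le N/2$, then has mass $W(A)$ times
\[
\frac{\bar K(N-a)}{\bar K(N)}\,\frac{w(a,N)}{w_\infty}.
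\]
This factor tends to one for fixed $a$ and, with probability tending to one, is bounded by $C$ for all $a\le N/2$. The remaining chains have total mass $R_N/w_\infty$. As $G<\infty$, the resulting measure converges in norm to $W$, and~\eqref{eq:norm} gives~(ii).
\medskip

\noindent{\bf (iii) The sign.} Let $\lambda>0$. By (i) and (ii), the probability that the long excursion $(a,b]$ is shorter than $N/2$ tends to zero. Given the contacts, it is negative with probability at most $e^{S(a,b)}=2(w(a,b)-w_\infty)$. The claim follows from~\eqref{eq:winf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:BM}]
Halve the times of the zeros of $Y$ and record the signs of the excursions. This gives the copolymer model in which $K(n)$ is the probability of a first return at time $2n$, so that $\alpha=\frac12$. Its charges are $(\omega_{2i-1}+\omega_{2i})/\sqrt2$ and its parameters are $(\sqrt2\lambda,\sqrt2h)$. The free energy is zero, so Theorem~\ref{th:cond} applies.

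Consider the event that the long excursion of $Y$ is positive, starts before time $2L$ and ends after time $2N-2L$. Its probability, averaged over the disorder, tends to one as first $N$ and then $L$ tend to infinity. On this event $|Y|\le2L$ outside the long excursion. The reweighting depends only on zeros and signs, so given these the long excursion has the same law as for simple random walk. In the free case it is a walk conditioned to stay positive, which converges under diffusive scaling to the Brownian meander~\cite{Bol}. In the constrained case it is a positive excursion of given length, which converges to the normalised Brownian excursion~\cite{Kai}. Its length takes one of finitely many values between $2N-4L$ and $2N$, and the result follows.
\end{proof}

\section{Criticality and the universal tail}\label{sec:tail}

The variables~\eqref{eq:Xi} also give a finite size criterion for delocalisation, of the kind used in~\cite{DGLT,To09}. Condition~\eqref{eq:H} is not assumed here.

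\begin{lem}[Finite size criterion]\label{lem:fs}
Let $\frac1{1+\alpha}<\theta<1$. There exists $\varepsilon>0$, depending only on $K$ and $\theta$, such that $F=0$ whenever $\E e^{\theta\sigma_1}\le1$ and $x_\ell(\theta)<\varepsilon$ for some $\ell\in\N$.
\end{lem}

\begin{proof}
Choose $\gamma<1+\alpha$ with $\gamma\theta>1$, and let $J_i=((i-1)\ell,i\ell]$. Consider an excursion $(b,a]$ with $b\in J_i$ and $a\in J_{i+d}$, where $d\ge1$. The numbers $p=i\ell+1-b$ and $q=a-(i+d-1)\ell$ lie in $\{1,\dots,\ell\}$, and
\[
a-b=p+q-1+(d-1)\ell\ge d\max\{p,q\}.
\]
By~\eqref{eq:potter} we get $K(a-b)\le C_2\,d^{-\gamma}\sqrt{K(p)K(q)}$, where $C_2$ depends only on $K$ and $\gamma$.

Sort the chains from $0$ to $n\ell$ by the indices $0=i_0<i_1<\dots<i_k=n$ of the blocks in which they have a contact. Using~\eqref{eq:w}, we obtain
\[
Z_{n\ell}\le\sum_{k\ge1}\ \sum_{0=i_0<\dots<i_k=n}\ \prod_{j=1}^k C_2\,(i_j-i_{j-1})^{-\gamma}\;\bar w\big(i_{j-1}\ell,(i_j-1)\ell\big)\;\Xi\big((i_j-1)\ell,i_j\ell\big).
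\]
Here the factor $\sqrt{K(1)}$ that the first excursion leaves at the origin supplies the factor $\sqrt{K(1)}$ required by the contact at $n\ell$ in the last block. The random factors in each product are independent, and $\E\bar w(s,t)^\theta\le2$ for all $s\le t$. Hence
\[
\E Z_{n\ell}^\theta\le\sum_{k\ge1}\ \sum_{d_1+\dots+d_k=n}\ \prod_{j=1}^k f(d_j),\qquad\text{where } f(d)=2C_2^\theta\,x_\ell(\theta)\,d^{-\gamma\theta}.
\]
Let $\varepsilon=(2C_2^\theta\sum_{d\geq1} d^{-\gamma\theta})^{-1}$. If $x_\ell(\theta)<\varepsilon$, then $\sum_df(d)<1$ and the right hand side is the probability that a terminating renewal process visits $n$. Thus $\E Z_{n\ell}^\theta\le1$. Jensen's inequality gives $\E\log Z_{n\ell}\le0$ for all $n$, and so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:tail}]
Let $\kappa$ be given by~\eqref{eq:kappa} and write $\theta_0=\frac1{1+\alpha}$. We have $\kappa\ge\theta_0$ by Lemma~\ref{lem:rare}, and $\kappa<1$ because $\E Z_n$ is unbounded. The upper bound on the tail is Proposition~\ref{prop:sum}. For the lower bound let $\theta>\kappa$. By~\eqref{eq:seed} we have $\P(G>y^j)\ge y^{-j\theta}$ for all $j$, and hence $\P(G>x)\ge(xy)^{-\theta}$ for all $x>1$. It remains to decide when $\kappa=\theta_0$.
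\medskip

\noindent{\bf (i) At the critical point.} Suppose that $\kappa>\theta_0$ and fix $\theta\in(\theta_0,\kappa)$. Then~\eqref{eq:H} holds by Proposition~\ref{prop:sum}. By Lemma~\ref{lem:block} there is $\ell$ with $x_\ell(\theta)<\varepsilon$, for the $\varepsilon$ of Lemma~\ref{lem:fs}. Moreover $\E e^{\theta\sigma_1}<1$ in the copolymer model, by Lemma~\ref{lem:mom}$(ii)$, and $\sigma_1=0$ in the pinning model. For fixed $\ell$, both $x_\ell(\theta)$ and $\E e^{\theta\sigma_1}$ are continuous in $(h,u)$. Lemma~\ref{lem:fs} therefore gives $F=0$ for some $h<h_c$, respectively some $u>u_c$. This contradicts (F1), so $\kappa=\theta_0$.
\medskip

\noindent{\bf (ii) Away from the critical point.} In the copolymer model let $M$ be the total length of the negative excursions of a chain, and $\delta=2\lambda(h-h_c)>0$. In the pinning model let $M$ be the number of excursions, and $\delta=u_c-u>0$. Let $Z_n^{\rm cr}(j)$ be the total weight, at the critical parameters, of the chains from $0$ to $n$ with $M=j$. Then
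\[
Z_n=\sum_{j\ge0}e^{-\delta j}Z_n^{\rm cr}(j).
\]
Lemma~\ref{lem:rare}, applied at the critical point, gives $\E Z_n^{\rm cr}(j)^{\theta_0}\le1$. Averaging over the disorder chain by chain gives $\E Z_n^{\rm cr}(j)\le e^{Cj}$. For $t\in(0,1)$ and $\theta=(1-t)\theta_0+t$, H\"older's inequality yields $\E Z_n^{\rm cr}(j)^\theta\le e^{Ctj}$. Hence
\[
\sup_n\E Z_n^\theta\le\sum_{j\ge0}e^{-(\delta\theta-Ct)j},
\]
which is finite for small $t$. By Lemma~\ref{lem:mom}$(i)$ we conclude that $\kappa\ge\theta>\theta_0$.
\end{proof}

\section{The critical pinning model without a shift}\label{sec:pin}

\begin{proof}[Proof of Theorem~\ref{th:pin}(ii)]
Let $\lambda=0$ and $u=u_c=u_a$. Then $\E\xi_1=1$ and $\E Z_n=r(n)$, and (F3) implies $\alpha<1$. By Lemma~\ref{lem:conv},
\begin{equation}\label{eq:first}
\sup_\ell\E\,\Xi(0,\ell)=\sup_\ell\sum_{1\le a\le b\le\ell}\sqrt{K(a)}\;r(b-a)\sqrt{K(\ell+1-b)}<\infty.
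\end{equation}
Changing finitely many $\xi_i$ changes the weights of all chains by factors that are bounded above and below. Hence $\{G<\infty\}$ is a tail event and has probability zero or one.

Suppose that it has probability one. In the notation of the proof of Lemma~\ref{lem:block} we have $\Xi(0,\ell)=\tilde\Xi$ and $U(\ell/2)\le2G_{>\ell/2}\to0$, while $U'$ has the law of $U(0)\le2G$. The bound~\eqref{eq:CS} and the reflection argument following it use no moment assumption. They show that $\Xi(0,\ell)\to0$ in probability. Together with~\eqref{eq:first} this gives $x_\ell(\theta)\to0$ for every $\theta\in(\frac1{1+\alpha},1)$. By Lemma~\ref{lem:fs} and the continuity of $x_\ell(\theta)$ in $u$, we get $F=0$ for some $u>u_c$. This is a contradiction, so $G=\infty$ almost surely.

As $\bar K$ is decreasing, it follows that $\Zf_N/\bar K(N)\ge\sum_{a\le N}Z_a\to\infty$ almost surely. On the other hand, consider the configurations of the free polymer with at most $L$ contacts, counting the origin. Their expected total weight is the probability that a sum of $L$ independent variables with law $K$ exceeds $N$. This is at most $L\bar K(\lfloor N/L\rfloor)$, which is $O(\bar K(N))$ for fixed $L$. Their total weight divided by $\bar K(N)$ is therefore tight, and the claim follows.
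\end{proof}

\section{Further comments and open questions}\label{sec:open}

\subsubsection*{The last contact at criticality.}
Our proof gives no rate in~\eqref{eq:tight}. In the critical hierarchical toy model of Derrida and Retaux~\cite{DR}, the probability that generation $k$ carries a positive energy is predicted to be of order $k^{-2}$. Identifying generations with dyadic scales suggests that, at criticality, the $\Q$-probability of a contact beyond $L$ has mean of order $1/\log L$. We have no proof of this.

\subsubsection*{Exact tail asymptotics.}
The two bounds in Theorem~\ref{th:tail} differ by a factor $x^{o(1)}$. Does $x^\kappa\,\P(G>x)$ converge to a positive limit under a non-lattice condition? The question is most interesting at the critical point.

\subsubsection*{Other excursion laws and correlated charges.}
If $\alpha=0$ the interval $[\frac1{1+\alpha},1)$ is empty, and Proposition~\ref{prop:sum} says nothing about the critical point. Independence of the charges enters Section~\ref{sec:gc} each time the partition function is restarted. It would be interesting to know for which correlated charges the critical polymer still condenses in one excursion.

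\appendix

\section{Regularly varying sequences}\label{app}

We use two standard consequences of~\eqref{eq:RV}, see~\cite[Section~1.5]{BGT}. The first is Potter's bound. For $0<\gamma<1+\alpha<\gamma'$ there is a constant $C$ such that
\begin{equation}\label{eq:potter}
C^{-1}\Big(\frac nm\Big)^{\gamma'}\le\frac{K(m)}{K(n)}\le C\Big(\frac nm\Big)^{\gamma}\qquad\text{for all }m\ge n\ge1.
\end{equation}
The second is Karamata's theorem, by which $\bar K(n)\sim nK(n)/\alpha$. Hence
\begin{equation}\label{eq:kara}
C^{-1}(n+1)K(n+1)\le\bar K(n)\le C(n+1)K(n+1)\qquad\text{for all }n\ge0.
\end{equation}
Both bounds extend to small arguments because $K$ is strictly positive.

\begin{lem}\label{lem:conv}
If $0<\alpha<1$, then $\sum_{1\le a\le b\le\ell}\sqrt{K(a)}\;r(b-a)\sqrt{K(\ell+1-b)}$ is bounded in $\ell$.
\end{lem}

\begin{proof}
By the local renewal theorem of Doney~\cite{Don}, we have $r(n)\sim\frac{\alpha\sin(\pi\alpha)}{\pi}\,(n^2K(n))^{-1}$. The sequences $r$ and $\sqrt K$ are thus regularly varying with indices $\alpha-1$ and $-\frac{1+\alpha}2$, both larger than $-1$. By Karamata's theorem their partial sums up to $\ell$ are at most $C\ell\,r(\ell)$ and $C\ell\sqrt{K(\ell)}$, respectively.

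In each term of the sum, one of the arguments $a$, $b-a$ and $\ell+1-b$ lies in $[\ell/3,\ell]$. We bound the corresponding factor by a constant multiple of its value at $\ell$, and sum freely over the other two arguments. This gives the bound $C\ell^2K(\ell)r(\ell)\le C$.
\end{proof}

\end{document}
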